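# Mordell and Mordell–Lang are decidable in the powers of a fixed abelian variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix an abelian variety $A$ over a number field $K$. We prove that there is an algorithm that finds all $K$-rational points on every curve of geometric genus at least $2$ in every power of $A$. There is no hypothesis on the Mordell–Weil rank or on automorphisms. More generally, the Mordell–Lang problem is decidable in all dimensions for every fixed finitely generated subgroup of $A(\overline{\mathbb Q})$ or of $\overline{\mathbb Q}^{\times}$. The algorithm depends on two integers attached to the group, which our proof does not compute. It is derived from a fully effective theorem: the points that violate a certain computable height bound lie in a number of height intervals that is independent of the degree and dimension of the varieties.

## 1. Introduction

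### 1.1. Known results

A curve of genus at least $2$ over a number field has finitely many rational points [Fa1, Vo]. A subvariety of an abelian variety or torus meets a finitely generated group in finitely many cosets [Fa2, La]. The proofs give no way to find these points and cosets. To my knowledge, the best results on this problem in characteristic zero are the following.

* **Small rank.** The Manin–Demjanenko method bounds heights under a rank hypothesis. It is explicit for transverse curves in a power $E^n$ of an elliptic curve and points of rank at most $n-1$ [CVV, VV]. Garcia-Fritz and Pasten [GP] give an explicit bound when the rank is small compared with the automorphism group. Methods of Chabauty type are not known to terminate.
* **Modularity.** There are effective bounds for curves mapping to Hilbert modular varieties over totally real fields of odd degree [Al]; see also [FK]. An algorithm for all curves exists under the Hodge, Tate and Fontaine–Mazur conjectures [AL].
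* **Tori.** Linear forms in logarithms handle curves [BG, §5.4] and some special varieties. They do not handle general $S$-unit equations in three or more unknowns.
* **Bounded families.** When the subvariety varies in a bounded family inside a fixed group, McQuillan [Mc] and von Buhren [vB] bound the points linearly in the height of the subvariety. Each family needs its own ineffective constant, so this gives no algorithm when the degree is unbounded.

In particular, decidability was open for rational points on curves in $E^2$, where $E/\mathbb Q$ is a fixed elliptic curve of rank $2$.

### 1.2. New results

**Theorem A.** *Let $A$ be an abelian variety over a number field $K$. There is an algorithm that computes $C(K)$, given a smooth projective geometrically irreducible curve $C/K$ and a $K$-morphism $C\to A^n$, with $n$ arbitrary, whose image is neither a point nor a translate of an elliptic curve.*

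For example, fix an elliptic curve $E/K$ of any rank. One algorithm then finds the rational points of all curves, of all genera, that have two independent maps to $E$ over $K$.

For the general statements, let $G$ be an abelian variety over $\overline{\mathbb Q}$ or the group $\mathbb G_m$, and put $g=\dim G\ge1$. Subvarieties are closed and irreducible over $\overline{\mathbb Q}$. An *algebraic coset* is a translate of a connected algebraic subgroup. For a subvariety $X\subset G^n$, let $X^\circ$ be the complement in $X$ of the union of the positive-dimensional algebraic cosets contained in $X$. The degree $\deg X$, the height $h(X)\ge 0$ and the canonical height $\hat h$ are fixed in §2.

**Theorem B.** *Let $\Gamma\subset G(\overline{\mathbb Q})$ be a subgroup of finite rank. There is a computable function $F:\mathbb N\to\mathbb N$ such that*
$$\hat h(Q)\le F(D)\,(1+h(X))$$
*for every $n\le D$, every subvariety $X\subset G^n$ of degree at most $D$, and every $Q\in X^\circ\cap\Gamma^n$.*

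**Theorem C.** *Let $\Gamma\subset G(\overline{\mathbb Q})$ be finitely generated. There is an algorithm that, given $n$ and a Zariski closed set $X\subset G^n$, writes $X\cap\Gamma^n$ as a finite union of cosets of subgroups of $\Gamma^n$. The first-order theory of $\Gamma$, with a predicate for each such $X$, is decidable.*

Thus Hilbert's tenth problem has a positive answer when the unknowns range over the rational points of a fixed abelian variety. It also has a positive answer when they range over the $S$-units of a number field, with the field and $S$ fixed. This includes $S$-unit equations in any number of unknowns.

These results come from a repulsion principle between points on different varieties. A *solution of type $(n,D)$* is a pair $(X,Q)$, where $X\subset G^{n'}$ is a subvariety with $n'\le n$ and $\deg X\le D$, and $Q\in X^\circ\cap\Gamma^{n'}$. For $c\ge1$, a *$c$-chain of type $(n,D)$* is a finite sequence of such solutions with
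$$\hat h(Q_i)>c\,(1+h(X_i)),\qquad \hat h(Q_{i+1})>c\,\hat h(Q_i).$$
A subsequence of a $c$-chain is again a $c$-chain.

**Theorem D.** *Given $G$ and positive integers $r,n,D$, one can compute an integer $c=c(G,r,n,D)$ with the following property. For every $\Gamma$ of rank at most $r$, every $c$-chain of type $(n,D)$ has length at most*
$$M=g\,r(r+1)/2.$$

So the solutions of type $(n,D)$ that violate $\hat h(Q)\le c(1+h(X))$ have their heights in at most $M$ intervals $[H,cH]$, common to all $X$. The essential point is that **$M$ does not depend on $n$ or $D$**. The usual covering of $\Gamma\otimes\mathbb R$ by narrow cones, as in [Re1], gives a bound that grows with both.

### 1.3. Scope and method

Theorem D is effective without qualification. Theorems A–C assert that algorithms exist. Their programs contain two integers $k\le M$ and $D_0$, which depend on $(G,\Gamma)$ and which we cannot compute. We therefore do not obtain a single algorithm for all $A$ and $K$, and the full effective Mordell conjecture is not proved here. The algorithms are not practical.

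Vojta's inequality says that large points of very different heights cannot be nearly parallel. We show that they cannot lie near any sufficiently "spread" linear configuration (§§4–5). We also show that among any $M+1$ points, some subfamily does lie near such a configuration (§3). Together these give Theorem D. The algorithm then searches for a chain of maximal length, and that chain bounds all other solutions (§7).

## 2. Conventions and the generalized Vojta inequality

Fix $\overline{\mathbb Q}\subset\mathbb C$. Embed $\mathbb G_m$ in $\mathbb P^1$. If $G=A$ is abelian, fix a projectively normal embedding $A\subset\mathbb P^\nu$ given by a basis $W_0,\dots,W_\nu$ of sections of a symmetric very ample line bundle $L$. Embed $G^n$ by the Segre map.

We write $h$ for the absolute logarithmic Weil height. On $A^n$, $\hat h$ is the associated Néron–Tate height. On $\mathbb G_m^n$, $\hat h=h$. For a subvariety $X$, $\deg X$ is the degree of its projective closure, and $h(X)$ is the Weil height of the Chow form of that closure. We freely use effective elimination theory over $\overline{\mathbb Q}$, and the fact that these heights can be computed to any precision.

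Let $\Gamma$ have rank at most $r$, where $r\ge1$. We give $\Gamma_{\mathbb R}=\Gamma\otimes\mathbb R$ a Euclidean norm. In the abelian case take $|x|^2=\hat h(x)$. For $\mathbb G_m$, the height extends to a norm on $\Gamma_{\mathbb R}$, and John's theorem gives a Euclidean norm with $|x|\le h(x)\le\sqrt r\,|x|$. Direct sums are always orthogonal.

Our one deep input is Rémond's generalized Vojta inequality [Re2], in the version for distinct factors due to Ange and Dill [Di, Theorem 1.1].

**Theorem V.** *Let $m\ge2$, and let $X_i\subset\mathbb P^{N_i}$, for $1\le i\le m$, be positive-dimensional subvarieties with $N_i\le N_0$ and $\deg X_i\le D$. Let $x=(x_i)\in\prod X_i(\overline{\mathbb Q})$. Let $\mathcal X\to\prod X_i$ be a morphism from an irreducible projective variety which is an isomorphism over a neighbourhood of $x$. For positive integers $a_i$, let $\mathcal N$ be the pullback of $\mathcal O(a_1,\dots,a_m)$ to $\mathcal X$. Let $\mathcal M$ be nef and $\mathcal P$ very ample on $\mathcal X$. Suppose that the following hold for positive integers $t_1,t_2,\mu,\delta,\theta,\kappa$.*

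* **(V1)** *There is a map $\mathcal P\to\mathcal N^{t_1}$, invertible near $x$, that takes a system $\Xi$ of homogeneous coordinates for $\mathcal P$ to monomials in the coordinates of the $\mathbb P^{N_i}$.*
* **(V2)** *The bundle $\mathcal P\otimes\mathcal M^{-1}$ is generated by a family $Z$ of at most $\mu$ sections. There is a map from it to $\mathcal N^{t_2}$, invertible near $x$, that takes these sections to polynomials. The coefficients of these polynomials, together viewed as one projective point, have height at most $\delta\sum a_i$.*
* **(V3)** *For all subvarieties $Y_i\subset X_i$ containing $x_i$, the strict transform $\mathcal Y$ of $\prod Y_i$ satisfies*
$$(\mathcal M^{\dim\mathcal Y}\cdot\mathcal Y)\ge\theta^{-1}\prod_i(\deg Y_i)^{-\kappa}a_i^{\dim Y_i}.$$

*There is an explicit positive integer $c_V$, depending only on $m,N_0,D,t_1,t_2,\mu,\delta,\theta,\kappa$, with the following property. If $a_i\ge c_Va_{i+1}$ for all $i<m$, and $h(x_i)\ge c_V(1+h(X_i))$ for all $i$, then*
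$$\sum_i a_ih(x_i)\le c_V\big(h(\Xi(x))-h(Z(x))\big).$$

Here $c_V$ is a common upper bound for the constants in [Di]. That paper uses the Arakelov height of $X_i$. It differs from ours by at most an explicit multiple of $\deg X_i$, which we have absorbed into $c_V$.

## 3. Two lemmas of linear algebra

Consider $\mathbb R^N=\bigoplus_{i=1}^m\mathbb R^{n_i}$ with $1\le n_i\le n$. We call the summands *blocks*.

**Definition.** Let $0<\eta\le1$. A subspace $U\subset\mathbb R^N$ is *$\eta$-spread* if $U\ne0$ and
$$\sum_{i\notin I}|u_i|^2\ge\eta^2|u|^2$$
for all $u\in U$ and all sets $I$ of at most $g\dim U$ indices.

This forces $m>g\dim U$, and so $m\ge2$.

**Lemma 3.1 (selection).** *Let $m_0=M+1$, and let $v_i\in\mathbb R^{n_i}\otimes\Gamma_{\mathbb R}$ be unit vectors for $1\le i\le m_0$. Let $\eta_1,\dots,\eta_r\in(0,1]$. Put $\epsilon_k=\sqrt{m_0}\sum_{j>k}\eta_j$, and assume $\epsilon_0<1$. Then there are $k\in\{1,\dots,r\}$, a set $J$ of indices, and an $\eta_k$-spread subspace $U\subset\bigoplus_{i\in J}\mathbb R^{n_i}$ such that $v_J=(v_i)_{i\in J}$ satisfies*
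$$\operatorname{dist}(v_J,U\otimes\Gamma_{\mathbb R})\le\epsilon_k.$$

*Proof.* For $k=r,r-1,\dots$ we construct $J_k$ and $U_k$ with
$$|J_k|\ge1+gk(k+1)/2,\qquad\dim U_k\le k,\qquad\operatorname{dist}(v_{J_k},U_k\otimes\Gamma_{\mathbb R})\le\epsilon_k.$$
Since $|v_{J_k}|\ge1>\epsilon_k$, these conditions imply $U_k\ne0$. So the construction cannot reach $k=0$.

Let $J_r$ contain all indices. Let $U_r$ be the smallest subspace with $v_{J_r}\in U_r\otimes\Gamma_{\mathbb R}$. Its dimension is at most $r$.

If $U_k$ is $\eta_k$-spread, we are done. Otherwise there are a unit vector $u\in U_k$ and a set $I$ with $|I|\le gk$ such that $|\operatorname{pr}u|<\eta_k$, where $\operatorname{pr}$ deletes the blocks in $I$. Put
$$J_{k-1}=J_k\setminus I,\qquad U_{k-1}=\operatorname{pr}(U_k\cap u^\perp).$$
Write the orthogonal projection of $v_{J_k}$ to $U_k\otimes\Gamma_{\mathbb R}$ as $u\otimes w+p$, with $p\in(U_k\cap u^\perp)\otimes\Gamma_{\mathbb R}$. Then $|w|\le\sqrt{m_0}$, so
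$$|v_{J_{k-1}}-\operatorname{pr}p|\le\epsilon_k+\eta_k\sqrt{m_0}=\epsilon_{k-1}.\qquad\square$$

Now let $V$ be a real or complex inner product space of dimension $g$ over its field of scalars. Let $U\subset\mathbb R^N$ be $\eta$-spread, and let $\Pi$ be the orthogonal projection onto $U^\perp$. It also acts on $V^N=\mathbb R^N\otimes V$. For a subspace $T\subset V^N$, let $\Delta(T)$ be the determinant of the form $|\Pi z|^2$ in an orthonormal basis of $T$.

**Lemma 3.2 (transversality).** *Let $T_i\subset V^{n_i}$ be independent random subspaces. Suppose that $\mathbb E\operatorname{dist}(w,T_i)^2\ge\lambda_i|w|^2$ for all $w\in V^{n_i}$, where $0<\lambda_i\le1$. Then*
$$\mathbb E\,\Delta\Big(\bigoplus_iT_i\Big)\ge\Big(\frac{\eta^2}{mg^2n^2}\Big)^m\prod_i\lambda_i.$$

*Proof.* Put $T=\bigoplus T_i$, $U_V=U\otimes V$ and $\ell=\dim U_V=g\dim U<m$. Let $P:T\to U_V$ be the orthogonal projection. Then
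$$\Delta(T)=\det(1-P^*P)=\det(1-PP^*).$$
So $\Delta(T)$ is the determinant on $U_V$ of the form $\operatorname{dist}(z,T)^2=\sum_i\operatorname{dist}(z_i,T_i)^2$.

Fix orthonormal coordinates on each $V^{n_i}$. Expanding in a real orthonormal basis of $V$ shows that the inequality defining "spread" also holds for $z\in U_V$.

We choose coordinate functionals $\xi_1,\dots,\xi_\ell$ on distinct blocks $i_1,\dots,i_\ell$ as follows. Given the first $j<\ell$ of them, take a unit vector $z\in U_V$ on which they vanish. Some coordinate $\xi_{j+1}$ on an unused block has $|\xi_{j+1}(z)|^2\ge\eta^2/(mgn)$. In the dual of $U_V$, its squared distance from the span of its predecessors is at least this number. Hence, with determinants taken on $U_V$,
$$|\det(\xi_1,\dots,\xi_\ell)|^2\ge\big(\eta^2/(mgn)\big)^\ell.\tag{1}$$

Let $\rho_j(z)$ be a uniformly random coordinate of the projection of $z_{i_j}$ to $T_{i_j}^\perp$, with all choices independent. The functionals $\rho_j$ are then independent, and
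$$|\rho_j(z)|\le\operatorname{dist}(z_{i_j},T_{i_j}),\qquad\mathbb E|\rho_j(z)|^2\ge\frac{\lambda_{i_j}}{gn}|z_{i_j}|^2\ge\frac{\lambda_{i_j}}{gn}|\xi_j(z)|^2.$$
The first inequality gives $\Delta(T)\ge|\det(\rho_1,\dots,\rho_\ell)|^2$.

With the other functionals fixed, this determinant is the value of the $j$-th functional at a fixed vector of $U_V$. So the second inequality lets us replace the $\rho_j$ by the $\xi_j$ one at a time:
$$\mathbb E|\det(\rho_1,\dots,\rho_\ell)|^2\ge|\det(\xi_1,\dots,\xi_\ell)|^2\prod_j\frac{\lambda_{i_j}}{gn}.$$
Now use (1), $\ell<m$ and $\lambda_i\le1$. $\square$

## 4. Vojta's inequality for spread subspaces

**Proposition 4.1.** *Given $G,r,m,n,D$ and a rational $\eta\in(0,1]$, one can compute an integer $c_1\ge1$ with the following property. Let $(X_i,Q_i)_{1\le i\le m}$ be a $c_1$-chain of type $(n,D)$, with $X_i\subset G^{n_i}$. Put $v=(Q_i/|Q_i|)_i\in\mathbb R^N\otimes\Gamma_{\mathbb R}$. Then for every $\eta$-spread subspace $U\subset\mathbb R^N$,*
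$$\operatorname{dist}(v,U\otimes\Gamma_{\mathbb R})^2=|\Pi v|^2\ge1/c_1.$$

The classical Vojta inequality is the case where $U$ is the diagonal. Here $U$ need not even be rational, so we approximate $\Pi$. For an integer $R\ge2N$, round the entries of $R\Pi$ symmetrically to nearest integers and add $N$ times the identity. The rounding error has operator norm at most $N/2$. We obtain a symmetric integer matrix $b$ with
$$0\le b-R\Pi\le2N\cdot\mathrm{Id},\qquad|b_{kl}|\le2R.\tag{2}$$
We will let $R\to\infty$, with all parameters of Theorem V independent of $R$.

In the rest of this section $G=A$ is abelian. The case $G=\mathbb G_m$ is in §5.

### 4.1. Tangent spaces

Give $V=\operatorname{Lie}A(\mathbb C)$ the Hermitian Riemann form of $L$. Let $\omega$ be the corresponding invariant $(1,1)$-form on any power of $A$. On a subvariety $Y$ of dimension $d$, choose a smooth point $y$ at random with law $\omega^d/\deg Y$.

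**Lemma 4.2.** *If $Y\subset A^n$ has finite stabilizer, then for all $w\in V^n$,*
$$H_Y(w):=\mathbb E\operatorname{dist}(w,T_yY)^2\ge(\nu+1)^{-n}(gn\deg Y)^{-gn}|w|^2.$$

*Proof.* If $H_Y(w)=0$, then $w$ is tangent to $Y$ at every smooth point. Then $\exp(\mathbb Cw)$ stabilizes $Y$, so $w=0$. Thus $H_Y$ is positive definite. Its eigenvalues are at most $1$.

Pull back $\omega^{d+1}$ by the addition map $Y\times A^n\to A^n$ and integrate over $Y$. The resulting $2$-form has integral cohomology class, being the slant product of an integral class with $[Y]$. To compute it, write $\omega=\omega_T+\omega_{T^\perp}$, where $T=T_yY$. For a real basis $\tau$ of $T$,
$$\omega^{d+1}(\tau,w,w')=(d+1)\,\omega^d(\tau)\,\omega_{T^\perp}(w,w').$$
So the $2$-form is the invariant form attached to $(d+1)(\deg Y)H_Y$.

This Hermitian form is therefore a polarization of $A^n$. Its Euler characteristic is a positive integer, and equals
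$$(\nu+1)^n\big((d+1)\deg Y\big)^{gn}\det H_Y.$$
Finally, $d+1\le gn$, and the least eigenvalue of $H_Y$ is at least $\det H_Y$. $\square$

This integrality argument, and a version of Lemma 3.2 for diagonal subspaces, also appear in Richard's recent preprint [Ri, §§2–4].

### 4.2. Addition formulas

For a family $f$ of polynomials and a place $v$, let $\|f\|_v$ be the largest norm of a member's coefficient vector. We use the $\ell^1$ norm at infinite places and the sup norm at finite places. Put $\sigma(f)=\sum_v\log\max(1,\|f\|_v)$, with the weights of the absolute height. This bounds the height of the family of coefficients, and it is subadditive for products.

We say that a tuple of forms *represents* a morphism to $A$ if, at each point, its value is either zero or a coordinate vector of the image.

By the theorem of the cube and projective normality, there are biquadratic forms $B_{ij}$ such that the matrix $(B_{ij}(x,y))$ is a nonzero multiple of $(W_i(x+y)W_j(x-y))$ at every point. Its columns represent $x+y$ and its rows represent $x-y$. Fix positive integers $\beta\ge\sigma(B)$ and $\gamma\ge\sup_A|h-\hat h|$. Both can be computed from $A$.

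**Lemma 4.3.** *Let $s,s'\ge1$ be integers and let $P,P'\in A(\overline{\mathbb Q})$. Each of the maps $(x,y)\mapsto sx\pm s'y$ is represented by a tuple $f$ that is nonzero at $(P,P')$, has bidegree at most $(4s^2,4s'^2)$, and satisfies $\sigma(f)\le2\beta(s^2+s'^2)$.*

*Proof.* Let $f_1=(W_0,\dots,W_\nu)$. For $s\ge2$, obtain $f_s$ by substituting $f_{\lceil s/2\rceil}$ and $f_{\lfloor s/2\rfloor}$ into a column of $B$, chosen so that $f_s(P)\ne0$. Then $f_s$ represents multiplication by $s$.

We have $\sigma(B(f,f'))\le\beta+2\sigma(f)+2\sigma(f')$ and $\lceil s/2\rceil^2+\lfloor s/2\rfloor^2\le(s^2+1)/2$. Induction gives $\deg f_s\le2s^2-1$ and $\sigma(f_s)\le\beta(s^2-1)$.

Do the same for $s'$ at $P'$, and substitute both tuples into a suitable column or row of $B$. $\square$

### 4.3. Proof of Proposition 4.1 for abelian varieties

Put $Q=(Q_i)\in A^N$ and, for large $R$,
$$s_i=\lfloor R/|Q_i|\rfloor,\qquad a_i=Rs_i^2,\qquad t=2mn.$$
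Index the factors of $A^N$ by $k,l$, with projections $p_k$. If $k$ lies in block $i$, write $s_{(k)}=s_i$ and $a_{(k)}=a_i$. Let $s$ be the diagonal matrix with entries $s_{(k)}$.

**The line bundle.** For $k<l$, let $\psi_{kl}=s_{(k)}p_k\mp s_{(l)}p_l$, with the minus sign exactly when $b_{kl}\ge0$. Put
$$e_k=ta_{(k)}-s_{(k)}^2\sum_l|b_{kl}|.$$
By (2), $e_k\ge0$. On $A^N$ define
$$\mathcal P=\mathcal N^t,\qquad\mathcal M'=\bigotimes_{k<l}\psi_{kl}^*L^{|b_{kl}|}\otimes\bigotimes_kp_k^*L^{e_k},\qquad\mathcal M=\mathcal P\otimes\mathcal M'^{-1}.$$
Expanding the squares shows that both the Riemann form of $\mathcal M$ and its canonical height are given by
$$q(z)=\sum_{k,l}b_{kl}s_{(k)}s_{(l)}\langle z_k,z_l\rangle.$$
By (2), $q(z)\ge R|\Pi sz|^2\ge0$, so $\mathcal M$ is nef. We restrict these bundles to $\mathcal X=\prod X_i$ and take $x=Q$.

**(V1)** holds with $t_1=t$ and with $\Xi$ the set of all monomials of multidegree $(ta_i)_i$.

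**(V2).** Let $Z$ consist of the sections
$$\prod_{k<l}(\psi_{kl}^*W_{j_{kl}})^{|b_{kl}|}\prod_k(p_k^*W_{j_k})^{e_k}.$$
They generate $\mathcal M'$, and there are at most $\mu=(\nu+1)^{(mn)^2}$ of them.

Represent each $\psi_{kl}$ by a tuple $f$ as in Lemma 4.3, nonzero at $Q$. The rule $\psi_{kl}^*W_j\mapsto f_j$ defines a map of line bundles, because the $\psi_{kl}^*W_j$ have no common zero. This map is invertible near $Q$.

Together these maps take $Z$ to polynomials whose degree in the $k$-th set of variables is at most
$$4s_{(k)}^2\sum_{l\ne k}|b_{kl}|+e_k\le4ta_{(k)}.$$
Multiply them all by one monomial, nonzero at $Q$, to make these degrees exactly $4ta_{(k)}$. The degrees are now constant within each block. So the polynomials can be rewritten in Segre coordinates with the same coefficients. Their height is at most
$$2\beta\sum_{k<l}|b_{kl}|\big(s_{(k)}^2+s_{(l)}^2\big)\le2\beta tn\sum_ia_i.$$
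Thus (V2) holds with $t_2=4t$ and $\delta=2\beta tn$.

**(V3).** Let $Y_i\subset X_i$ be a subvariety containing $Q_i$. Since $Q_i\in X_i^\circ$, its stabilizer is finite. Put $Y=\prod Y_i$, $d_i=\dim Y_i$ and $d=\sum d_i$.

The matrix $s$ preserves $T_yY=\bigoplus T_{y_i}Y_i$. Hence the determinant of $q$ on $T_yY$ is at least
$$R^d\prod_is_i^{2d_i}\cdot\Delta(T_yY)=\prod_ia_i^{d_i}\cdot\Delta(T_yY).$$
The measure $\omega^d$ on $Y$ has mass at least $1$, and it is proportional to the product of the measures on the $Y_i$. Therefore
$$(\mathcal M^d\cdot Y)\ge\prod_ia_i^{d_i}\cdot\mathbb E\,\Delta(T_yY).$$
Lemmas 3.2 and 4.2 now give (V3), with
$$\kappa=gn,\qquad\theta=\big\lceil m(\nu+1)^n(gn)^{gn+2}\eta^{-2}\big\rceil^m.$$

**Conclusion.** Let $c_V$ be the constant for these parameters, with $N_0=(\nu+1)^n$. Put $c_1=12(mn)^2\gamma c_V$. The chain inequalities give
$$h(Q_i)\ge\hat h(Q_i)/2\ge c_V(1+h(X_i)).$$
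In particular $X_i$ is not a point, since then $h(X_i)=h(Q_i)$. As $R\to\infty$, the ratio $a_i/a_{i+1}$ tends to $\hat h(Q_{i+1})/\hat h(Q_i)>c_V$. So Theorem V applies for large $R$.

We have
$$h(\Xi(Q))-h(Z(Q))=\sum_k(ta_{(k)}-e_k)\,h(p_kQ)-\sum_{k<l}|b_{kl}|\,h(\psi_{kl}Q).$$
By (2), the absolute values of the coefficients sum to at most $3N^2\sum a_i$. Replacing $h$ by $\hat h$ on the right gives $q(Q)$. Theorem V therefore yields
$$\tfrac12\sum_ia_i\hat h(Q_i)\le c_V\Big(q(Q)+3N^2\gamma\sum_ia_i\Big).$$
Divide by $R^3$ and let $R\to\infty$. Then $a_i/R^3\to1/\hat h(Q_i)<1/c_1$ and $q(Q)/R^3\to|\Pi v|^2$. We get
$$m/2\le c_V|\Pi v|^2+m/4.$$
Hence $|\Pi v|^2\ge1/c_1$. $\square$

## 5. Proof of Proposition 4.1 for $\mathbb G_m$

Here $g=1$ and $V=\mathbb R$. Tropical cones take the place of tangent spaces.

We use the following standard facts [ST]. A $d$-dimensional subvariety $Y$ of a torus has a tropicalization, which is a rational fan of pure dimension $d$. Tropicalization commutes with products, and with closures of images under homomorphisms. Call the linear span $T$ of a maximal cone a *tropical tangent space* of $Y$, and let $T_{\mathbb Z}$ be its lattice of integer points. For every homomorphism $\phi$ from the torus to $\mathbb G_m^d$,
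$$\deg(\phi|_Y)\ge|\det(\phi:T_{\mathbb Z}\to\mathbb Z^d)|,\tag{3}$$
where the degree is $0$ if $\phi|_Y$ is not dominant. Indeed, if the determinant is nonzero, apply the multiplicity formula [ST, Theorem 1.1] at a generic point of the image of the cone.

**Lemma 5.1.** *If $Y\subset\mathbb G_m^n$ has finite stabilizer, it has tropical tangent spaces $T^1,\dots,T^n$ such that, for all $w\in\mathbb R^n$,*
$$\frac1n\sum_j\operatorname{dist}(w,T^j)^2\ge(n2^{n^2})^{-n}(\deg Y)^{-2n^2}|w|^2.$$

*Proof.* Suppose that a nonzero integer vector lies in every tropical tangent space. The quotient by the corresponding one-dimensional subtorus then lowers the dimension of $Y$. So this subtorus stabilizes $Y$, which is impossible. Hence there are $T^1,\dots,T^n$, with repetitions allowed, whose intersection is zero.

Apply (3) to the coordinate projections. It shows that the Plücker coordinates of $T^j_{\mathbb Z}$ have absolute value at most $\deg Y$. So its Gram determinant $q_j$ is at most $2^n(\deg Y)^2$. The orthogonal projection onto $T^j$ has entries in $q_j^{-1}\mathbb Z$.

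The form in the statement is thus positive definite, has eigenvalues at most $1$, and has entries in $(n\prod q_j)^{-1}\mathbb Z$. Its least eigenvalue is at least its determinant, which is at least $(n\prod q_j)^{-n}$. $\square$

**The line bundle.** Keep $b$, $s_i=\lfloor R/|Q_i|\rfloor$ and $s$ as before, but now put $a_i=Rs_i$. Let $\Phi$ be the endomorphism of $\mathbb G_m^N$ with matrix $bs$. Let $\mathcal X\subset\prod\overline{X_i}\times(\mathbb P^1)^N$ be the closure of the graph of $\Phi$ over $\prod X_i$. Put
$$\mathcal M=\mathcal O(s_1,\dots,s_m)\boxtimes\mathcal O(1,\dots,1),\qquad\mathcal P=\mathcal N\otimes\mathcal M.$$
Both are very ample on $\mathcal X$.

**(V1).** Let $\Xi$ be the monomial coordinates of $\mathcal P$. The $k$-th component of $\Phi$ is given by two monomials of degree $|b_{kl}|s_{(l)}$ in the $l$-th pair of homogeneous variables. Substituting them turns $\Xi$ into monomials of degree at most $(2N+2)a_{(l)}$ in that pair. After padding the degrees as in §4.3, we get (V1) with $t_1=2mn+2$.

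**(V2).** The bundle $\mathcal P\otimes\mathcal M^{-1}=\mathcal N$ is generated by the products over $i$ of the $a_i$-th power of one Segre coordinate of $\overline{X_i}$. So (V2) holds with $t_2=\delta=1$ and $\mu=2^{mn}$.

**(V3).** Let $Y_i,Y,d_i,d$ be as in §4.3. Let $\Psi$ be the $2N\times N$ matrix obtained by stacking $b$ on the identity. Then $\mathcal M$ is the product of the pullbacks of $\mathcal O(1)$ by the $2N$ characters given by the rows of $\Psi s$. These pullbacks are nef. So $(\mathcal M^d\cdot\mathcal Y)\ge\deg(\phi|_Y)$ whenever $\phi$ consists of $d$ of these rows.

Let $T=\bigoplus T_i$ be a tropical tangent space of $Y$. By (2),
$$R|\Pi z|\le|bz|+2N|z|\le3N|\Psi z|.$$
The lattice $T_{\mathbb Z}$ has covolume at least $1$, and $s$ preserves $T$. So the Gram determinant of $|\Psi sz|^2$ on $T_{\mathbb Z}$ is at least $(3N)^{-2d}\Delta(T)\prod a_i^{2d_i}$. By the Cauchy–Binet formula, it is the sum of the squares of at most $4^N$ determinants of the kind in (3). Hence
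$$(\mathcal M^d\cdot\mathcal Y)\ge(6N)^{-N}\Delta(T)^{1/2}\prod_ia_i^{d_i}.$$
Apply Lemma 3.2 with each $T_i$ uniformly distributed on the spaces given by Lemma 5.1. Some $T$ has $\Delta(T)$ at least the mean. This gives (V3) with $\kappa=n^2$ and a computable $\theta=\theta(m,n,\eta)$.

**Conclusion.** Put $c_1=mnr\,c_V^2$. We have $|Q_i|\le h(Q_i)\le\sqrt{nr}\,|Q_i|$. So the limit of $a_i/a_{i+1}$ exceeds $c_1/\sqrt{nr}>c_V$. As before, no $X_i$ is a point. For large $R$, Theorem V gives
$$\sum_ia_ih(Q_i)\le c_V\Big(\sum_is_ih(Q_i)+h(\Phi Q)\Big).$$
Divide by $R^2$ and let $R\to\infty$. We get $m\le c_Vh(\Pi v)\le c_V\sqrt{Nr}\,|\Pi v|$. Hence $|\Pi v|^2\ge1/c_1$. $\square$

## 6. Proof of Theorem D

Let $m_0=M+1$. Let $c_1(\eta)$ be the largest of the constants of Proposition 4.1 for $2\le m\le m_0$. Define
$$\eta_1=\frac1{2rm_0},\qquad\eta_{k+1}=\frac{\eta_k}{c_1(\eta_k)},\qquad c=\max_{1\le k\le r}c_1(\eta_k).$$
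In the notation of Lemma 3.1, we have $\epsilon_0\le1/2$. For $1\le k\le r$,
$$\epsilon_k\le rm_0\eta_{k+1}\le\frac1{2c_1(\eta_k)}.$$

Suppose that there is a $c$-chain of length $m_0$. Apply Lemma 3.1 to the vectors $v_i=Q_i/|Q_i|$. It gives a subchain, indexed by $J$, and an $\eta_k$-spread subspace $U$ with
$$\operatorname{dist}(v_J,U\otimes\Gamma_{\mathbb R})^2\le\epsilon_k^2<1/c_1(\eta_k).$$
This contradicts Proposition 4.1. $\square$

## 7. The algorithms

**Lemma 7.1.** *Given a subvariety $X\subset G^n$, one can compute closed sets $Z_1\supset Z_2\supset\cdots$ such that $Z_j=X\setminus X^\circ$ for all large $j$. If $X$ has finite stabilizer, then $Z_j\ne X$ for all large $j$.*

*Proof.* For $u\in\operatorname{Lie}G^n$, let $\partial_u$ be the invariant derivation. Consider the pairs $(x,[u])\in X\times\mathbb P(\operatorname{Lie}G^n)$ such that $\partial_u^if(x)=0$ for all $i\le j$ and all local equations $f$ of $X$. They form a computable closed set. Let $Z_j$ be its projection to $X$.

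By noetherianity these sets of pairs stabilize. Their limit consists of the pairs for which the translate of $\exp(\mathbb Cu)$ by $x$ lies in $X$. The Zariski closure of $\exp(\mathbb Cu)$ is a connected algebraic subgroup of positive dimension. This proves the first claim.

The group $G^n$ has only countably many connected algebraic subgroups, and all are defined over $\overline{\mathbb Q}$. Suppose $Z_j=X$ for all $j$. Then $X(\mathbb C)$ is the countable union, over the nontrivial connected subgroups $B$, of the closed sets $\{x:x+B\subset X\}$. One of these sets must be $X$, so the stabilizer is infinite. $\square$

### Proof of Theorem B

Enlarge $\Gamma$ to the division group of a finitely generated group of rank $r\ge1$. Its elements can then be enumerated.

Put $c(D)=c(G,r,D,D)$. Call a $c(D)$-chain of type $(D,D)$ a *chain of level $D$*. The chains of all levels can be recursively enumerated, together with their levels. Indeed, the condition $Q\in X^\circ$ is certified by $Q\in X\setminus Z_j$ for some $j$. The chain conditions are strict inequalities between computable real numbers.

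Let $k(D)$ be the greatest length of a chain of level $D$, allowing the empty chain. By Theorem D, $0\le k(D)\le M$ for **every** $D$. Put
$$k=\limsup_{D\to\infty}k(D).$$
Then $k(D)=k$ for infinitely many $D$. There is also an integer $D_0$ such that $k(D)\le k$ for all $D\ge D_0$.

Consider the following program, which contains $k$ and $D_0$ as constants.

> On input $D$, search for an integer $D'\ge\max(D,D_0)$ and a chain of level $D'$ and length $k$. Compute an integer $H\ge1$ that bounds the canonical heights of its points. Output $F(D)=c(D')H$.

The search terminates, because $k(D')=k$ for infinitely many $D'$. So $F$ is a computable function.

Suppose that a solution $(X,Q)$ of type $(D,D)$ has $\hat h(Q)>F(D)(1+h(X))$. It is also of type $(D',D')$, and it can be appended to the chain that was found. This gives $k(D')\ge k+1$, contradicting $D'\ge D_0$. $\square$

Fixing a limit superior as finite advice is a familiar device in computability theory. Using one exceptional solution to bound the others goes back to Thue. The uniformity of $M$ in Theorem D is what allows the two to be combined.

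### Proof of Theorem A

The image $X$ of $C$ is a curve that is not an algebraic coset, so $X^\circ=X$. By the Mordell–Weil theorem, Theorem B applies to $\Gamma=A(K)$. It gives a computable bound for the height of the points of $X(K)$. List these points, and compute the $K$-points in their finite fibres in $C$. $\square$

### Proof of Theorem C

Write $G$ additively. The group $\Gamma'=\operatorname{End}(G)\cdot\Gamma$ is finitely generated, and $\Gamma'^n$ is stable under $\operatorname{End}(G^n)$. Fix once and for all generators of $\operatorname{End}(G)$, and generators and relations for $\Gamma\subset\Gamma'$. We can then list the elements of $\Gamma'^n$ of bounded height.

Every connected algebraic subgroup $B\subset G^n$ is the identity component of the kernel of some $\phi_B\in\operatorname{End}(G^n)$. For abelian varieties this follows from Poincaré reducibility, and for tori it is clear. We find $\phi_B$ by search.

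**Step 1.** We compute finitely many algebraic cosets contained in $X$ that cover $X\cap\Gamma'^n$. We use recursion on $\dim X$, and may assume that $X$ is irreducible. Compute the identity component $B$ of its stabilizer. There are three cases.

1. If $\dim B=\dim X$, then $X$ is an algebraic coset. Output it.
2. If $\dim B=0<\dim X$, use Lemma 7.1 to find $j$ with $Z_j\ne X$. Since $X\setminus Z_j\subset X^\circ$, Theorem B lets us list the points of $\Gamma'^n$ on $X\setminus Z_j$. Output them, and recurse on $Z_j$.
3. Otherwise $X'=\phi_B(X)$ is a closed subvariety of smaller dimension. It is not an algebraic coset, because $X$ is a component of $\phi_B^{-1}(X')$. Recursion gives algebraic cosets $C_j\subsetneq X'$ that cover $X'\cap\Gamma'^n$. The proper closed subsets $X\cap\phi_B^{-1}(C_j)$ of $X$ cover $X\cap\Gamma'^n$. Recurse on them.

**Step 2.** We compute $(x+B)\cap\Gamma^n$ for each algebraic coset $x+B$ from Step 1. A search among points of bounded height decides whether $\phi_B(x)\in\Gamma'^n$. If it is not, the intersection is empty.

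If it is, solve $\phi_B(y)=\phi_B(x)$ for $y\in\Gamma^n$ by linear algebra over $\mathbb Z$. The solution set is either empty or a coset $y_0+\Lambda$, where $\Lambda=\Gamma^n\cap\ker\phi_B$. Let $e$ be the number of components of $\ker\phi_B$, so that $e\Lambda\subset B$. Then $(x+B)\cap\Gamma^n$ is a union of some of the finitely many cosets of $e\Lambda$ in $y_0+\Lambda$. Test one representative of each.

This proves the first assertion. It also translates each predicate $X$, effectively, into a formula in the language of abelian groups with constants from $\Gamma$. The theory of a finitely generated abelian group with constants is interpretable in Presburger arithmetic, so it is decidable. $\square$
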